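\documentclass{amsart}

\usepackage{amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{chunk}[equation]{}

\newcommand{\mco}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\vf}{\varphi}
\newcommand{\bs}{\boldsymbol}
\newcommand{\ov}{\overline}
\newcommand{\lra}{\longrightarrow}
\newcommand{\xra}{\xrightarrow}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
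\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\WD}{WD}

\begin{document}

\title[Adjoint Selmer groups and congruence ideals]{Adjoint Selmer groups and
congruence ideals\\ without residual hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Newton and Thorne, and then Thorne, proved that adjoint Bloch--Kato Selmer groups
of polarizable automorphic Galois representations are finite, assuming nothing
about the residual representation. We prove, under Thorne's hypothesis, that the
Selmer group multiplied by an explicit scalar has order at most a congruence
number. The scalar depends only on the Galois image. The main step is a
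reciprocity law for self-extensions of Hecke modules.
\end{abstract}

\maketitle

\section{Introduction}

The relation between adjoint Selmer groups and congruences was established in the
work of Flach~\cite{Flach92}, Wiles~\cite{Wiles}, and Taylor and Wiles~\cite{TW}.
Flach showed that, at suitable primes, the modular degree of an elliptic curve
annihilates the Selmer group of its symmetric square. Wiles and Taylor identified
the order of an adjoint Selmer group with a congruence number. These theorems, and
later ones such as those in~\cite{DFG,CHT}, require the residual representation to
have large image.

For an arbitrary residual representation the known results are qualitative. Let
$\rho$ be the $p$-adic Galois representation of a regular algebraic, polarizable,
cuspidal automorphic representation of $\GL_n$ over a CM field $F$. Improving on
his work with Newton~\cite{NT}, Thorne~\cite{Thorne} proved that the adjoint Selmer
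group of $\rho$ is finite whenever $\rho$ is irreducible over $F(\mu_{p^\infty})$.
These papers give no bound for its order. Khare and
Patrikis~\cite[Introduction]{KP} raise the problem of finding an explicit bound in
this generality. They find one for Hilbert modular forms satisfying the
Taylor--Wiles hypothesis at a prime $p\ge5$, and leave open both higher rank and
small residual image. The purpose of this paper is to solve their problem.

Throughout, $p$ is any prime, $E/\QQ_p$ is a finite extension with ring of integers
$\mco$ and uniformizer $\varpi$, and $\ord$ is the valuation with $\ord\varpi=1$.
Lengths are taken over $\mco$. Let $F^+$ be a totally real field. We consider a
definite unitary group in $n$ variables attached to a CM extension $F/F^+$, or else
a definite quaternion algebra over $F=F^+$, in which case $n=2$; see
\ref{ch:forms} for the precise setting. Let $M$ be the $\mco$-module of automorphic
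forms on this group of some weight and level, $\TT$ its Hecke algebra, and
$\lambda\colon\TT\to\mco$ a system of eigenvalues, with kernel $\fp$. The
\emph{congruence ideal} of $M$, in the sense of~\cite{IKMsurvey}, is
\[
\eta_\lambda(M):=\bigl(\phi(m)\mid m\in M[\fp],\ \phi\in\Hom_\TT(M,\mco)\bigr)
\subseteq\mco\,,
\]
where $M[\fp]$ is the submodule annihilated by $\fp$. It contains the classical
congruence ideal $\lambda(\TT[\fp])$, and so is nonzero. If $M$ has a perfect
pairing for which $\TT$ is self-adjoint, and $M[\fp]=\mco f$, then it is generated
by $\langle f,f\rangle$.

Let $\rho\colon G_F\to\GL_n(\mco)$ be the representation attached to $\lambda$. Let
$\fg$ be its adjoint representation of $G_{F^+}$, on $\Mat_n(\mco)$ in the unitary
case and on the matrices of trace zero in the quaternionic case. The group we wish
to bound is
\[
\Sel(\rho):=H^1_f(F^+,\fg\otimes_\mco E/\mco)\,.
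\]
By Burnside's theorem, $\rho\otimes E$ is absolutely irreducible over
$F(\mu_{p^\infty})$ if and only if for some integer $a\ge0$ one has
\begin{equation}
\label{eq:a}
\varpi^a\Mat_n(\mco)\subseteq\sum_{g\in G_{F(\mu_{p^\infty})}}\mco\,\rho(g)\,.
\end{equation}

Our main result is the following.

\begin{theorem}
\label{intro:main}
If \eqref{eq:a} holds, then $\Sel(\rho)$ is finite and
\[
\length\bigl(8\varpi^{5a}\cdot\Sel(\rho)\bigr)\le
\length\bigl(\mco/\eta_\lambda(M)\bigr)\,.
\]
In particular, the ideal $8\varpi^{5a}\eta_\lambda(M)$ annihilates $\Sel(\rho)$. If
$p$ is odd and $\rho\bmod\varpi$ is absolutely irreducible over
$F(\mu_{p^\infty})$, then $\length\Sel(\rho)\le\length(\mco/\eta_\lambda(M))$.
\end{theorem}

The weight and the level at $p$ are arbitrary, $p$ may be $2$, and
$\rho\bmod\varpi$ may be trivial. There are no local error terms. For the order of
the full group one obtains
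\begin{equation}
\label{eq:order}
\length\Sel(\rho)\le\length\bigl(\mco/\eta_\lambda(M)\bigr)
+(5a+3\ord2)\length H^1(G_{F^+,S},\fg/\varpi\fg)\,,
\end{equation}
where $S$ is the set of bad places. The theorem is proved in
Section~\ref{se:bounds}. After one quadratic base change it applies to every
representation covered by~\cite[Theorem~A]{Thorne}, and to every non-CM regular
algebraic Hilbert cusp form at every prime; see~\ref{ch:basechange}. The proof uses
neither patching nor deformation rings, and it is independent of the finiteness
theorems in~\cite{NT,Thorne}.

The commutative algebra needed is contained in the next statement, which is
Theorem~\ref{th:form}. It extracts from $r$ separate first order deformations of a
module a single alternating form on a conormal module.

\begin{theorem}
\label{intro:form}
Let $\fp$ be an ideal in a commutative ring $A$, let $y_1,\dots,y_r$ be in $\fp$,
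and let $M$ be an $A$-module that deforms along $y_1,\dots,y_r$, in the sense of
\textup{\ref{ch:deforms}}. For each $m\in M[\fp]$ there is an $A$-linear map
$\bigwedge^r(\fp/\fp^2)\to M/\fp M$ that sends $y_1\wedge\dots\wedge y_r$ to the
class of $m$.
\end{theorem}

This is a relative of Brochard's results on independent sequences~\cite{Brochard},
and of the behavior of congruence modules under regular sequences found by Iyengar,
Khare and Manning~\cite{IKM}; see also~\cite{IKMU}. In contrast with~\cite{IKM}, the
ring $A_\fp$ need not be regular. The alternating form plays the part of an element
of a Stark system~\cite{MR}.

The deformations are constructed in Section~\ref{se:reciprocity}. Each auxiliary
prime of norm congruent to $1$ modulo a high power of $p$ gives an extension of
$M/p^NM$ by itself, by the recipe that defines Venkatesh's derived Hecke
operators~\cite{Venkatesh}. Theorem~\ref{th:reciprocity} says that, along this
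extension, inertia at the auxiliary prime is deformed in the direction of the
Frobenius matrix. Nothing is assumed about the eigenvalues of Frobenius and no
eigenspace is selected, which is why the residual image plays no role.
Section~\ref{se:traces} converts deformations of traces into cocycles. The idea of
bounding a Selmer group with cocycles obtained from Hecke algebras of auxiliary
level is due to Wiles~\cite[Chapter~3]{Wiles}; it is developed in different ways
in~\cite{Kisin,Urban,KP}.

\begin{chunk}
We close with some remarks on the scope of Theorem~\ref{intro:main}. Read from left
to right, it says that Selmer classes force congruences between $\lambda$ and other
eigensystems of the same weight and level, even at Eisenstein primes. It is also
uniform: by Nakayama's lemma, \eqref{eq:a} depends only on
$\rho\bmod\varpi^{a+1}$, so one scalar serves for all forms, of all weights and
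levels, whose representations agree to that precision.

When a minimal $R=\TT$ theorem with formally smooth local deformation rings is
available, as in~\cite{CHT}, the last inequality in the theorem is an equality, so
it cannot be improved in general. We make no such claim for the scalar
$8\varpi^{5a}$. We also do not prove the exact formula predicted by Bloch and
Kato~\cite{BK}, which involves periods and Tamagawa factors.
\end{chunk}

\section{Self-extensions and conormal modules}
\label{se:extensions}

In this section $A$ is a commutative ring, $\fp$ is an ideal in $A$, and
$\bs y=y_1,\dots,y_r$ is a sequence in $\fp$.

\begin{chunk}
\label{ch:deforms}
We say that an $A$-module $M$ \emph{deforms along $\bs y$} if $\bs yM=0$ and for
each $j$ there is an exact sequence of $A$-modules
\[
0\lra M\xra{\ i_j\ }X_j\xra{\ \pi_j\ }M\lra0
\]
such that $y_j$ acts on $X_j$ as $i_j\pi_j$, and $y_kX_j=0$ for $k\ne j$. No
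compatibility between the $r$ sequences is required.
\end{chunk}

\begin{theorem}
\label{th:form}
If $M$ deforms along $\bs y$, then for each $m\in M[\fp]$ there is an $A$-linear map
$\xi\colon\bigwedge^r(\fp/\fp^2)\to M/\fp M$ with
$\xi(y_1\wedge\dots\wedge y_r)=m+\fp M$.
\end{theorem}

\begin{proof}
Choose a surjection $x\colon P\to\fp$ with $P$ free, and elements $u_j\in P$ with
$x(u_j)=y_j$. For an $A$-module $X$ let $C(X):=\Hom_A(\bigwedge^\bullet P,X)$ be the
Koszul complex, with differential $\partial f=x\wedge f$, and let $H^\bullet(X)$ be
its cohomology. Thus $H^0(M)=M[\fp]$. Contraction with $u\in P$ is an operator
$\iota_u$ of degree $-1$ satisfying
\[
\partial\iota_u+\iota_u\partial=x(u)\,.
\]
It therefore acts on $H^\bullet(M)$ when $x(u)M=0$.

The functor $C$ is exact, so $X_j$ gives a connecting map
$\beta_j\colon H^\bullet(M)\to H^{\bullet+1}(M)$. Suppose $x(u)M=0$. Let $f$ be a
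cocycle in $C(M)$ and $\tilde f$ a lift to $C(X_j)$. Then $\iota_u\tilde f$ lifts
$\iota_uf$, so $(\beta_j\iota_u+\iota_u\beta_j)[f]$ is represented by
$i_j^{-1}(x(u)\tilde f)$. Hence on $H^\bullet(M)$ one has
\[
\beta_j\iota_{u_k}+\iota_{u_k}\beta_j=
\begin{cases}1&j=k\\0&j\ne k\end{cases}
\qquad\text{and}\qquad
\beta_j\iota_u+\iota_u\beta_j=0\quad\text{for }u\in\Ker x\,.
\]
Set $\zeta:=\beta_1\cdots\beta_r(m)\in H^r(M)$. Contractions vanish on $H^0(M)$, so
these relations give
\[
\iota_{u_r}\cdots\iota_{u_1}\zeta=m\qquad\text{and}\qquad
\iota_u\zeta=0\quad\text{for }u\in\Ker x\,.
\]
The differential on $C(M/\fp M)$ is zero, so the image of $\zeta$ in
$H^r(M/\fp M)$ is a linear map $\bigwedge^rP\to M/\fp M$. By the second equality it
factors through $\bigwedge^r\fp$, and hence through $\bigwedge^r(\fp/\fp^2)$. By the
first it has the required value.
\end{proof}

We use the theorem in the following numerical form. Given a map of $\mco$-algebras
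$\lambda\colon A\to\mco$, we view $\mco/\varpi^k$ as an $A$-module through
$\lambda$. Derivations are always $\mco$-linear.

\begin{corollary}
\label{co:index}
Let $\lambda\colon A\to\mco$ be a map of $\mco$-algebras with kernel $\fp$, and let
$M$ deform along $\bs y$. Let $\varpi^k\mco^r\subseteq\Lambda\subseteq\mco^r$ be a
submodule such that
\[
(\delta y_1,\dots,\delta y_r)\in\Lambda/\varpi^k\mco^r
\quad\text{for every derivation }\delta\colon A\to\mco/\varpi^k\,.
\]
Then $\varpi^{\length(\mco^r/\Lambda)}$ divides $\phi(m)$ for each $m\in M[\fp]$ and
each $A$-linear map $\phi\colon M\to\mco/\varpi^{rk}$.
\end{corollary}

\begin{proof}
Set $\Phi:=\fp/\fp^2$. Theorem~\ref{th:form} gives a linear map
$\xi\colon\bigwedge^r\Phi\to\mco/\varpi^{rk}$ with
$\xi(y_1\wedge\dots\wedge y_r)=\phi(m)$. Choose a matrix in $\GL_r(\mco)$ that
carries $\Lambda$ to $\bigoplus_j\varpi^{l_j}\mco$, and let $y_1',\dots,y_r'$ be the
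transform of $\bs y$ by this matrix. Derivations $A\to\mco/\varpi^k$ are the same as
linear maps $\Phi\to\mco/\varpi^k$, and by hypothesis all of them vanish on
$\varpi^{k-l_j}y_j'$. Hence $\varpi^{k-l_j}y_j'$ lies in $\varpi^k\Phi$. Taking the
exterior product of these elements and applying $\xi$ gives
$\varpi^{rk-\sum l_j}\phi(m)=0$ in $\mco/\varpi^{rk}$, which is the assertion.
\end{proof}

\section{Traces and cocycles}
\label{se:traces}

We compare first order deformations of a representation with those of its trace.
For residually irreducible representations Lemma~\ref{le:inner} is due to
Carayol~\cite{Carayol}. Results of the same kind for arbitrary residual
representations, with unspecified constants, are proved in~\cite[\S2]{NT}.

\begin{chunk}
\label{ch:units}
Let $\rho\colon B\to\Mat_n(\mco)$ be a map of associative $\mco$-algebras whose
image contains $\varpi^a\Mat_n(\mco)$, and set $J:=\Ker\rho$. For an $\mco$-module
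$W$, a \emph{derivation} $d\colon B\to\Mat_n(W)$ is a linear map with
$d(xx')=\rho(x)d(x')+d(x)\rho(x')$. When $B$ is a group algebra, the rule
$\alpha(g)=d(g)\rho(g)^{-1}$ identifies derivations with cocycles for the adjoint
action, and inner derivations with coboundaries.

Let $e_{ij}$ be the matrix units, and choose $b_{ij}\in B$ with
$\rho(b_{ij})=\varpi^ae_{ij}$. For $x\in B$ set
\[
z_i(x):=xb_{i1}-\sum_j\rho(x)_{ji}\,b_{j1}\,.
\]
These elements lie in $J$, and a direct computation gives
\begin{equation}
\label{eq:z}
z_i(xx')=xz_i(x')+\sum_j\rho(x')_{ji}\,z_j(x)\qquad\text{and}\qquad
\sum_i\rho(x)_{ji}\,e_{1i}=e_{1j}\rho(x)\,.
\end{equation}
\end{chunk}

\begin{lemma}
\label{le:inner}
If $d\colon B\to\Mat_n(W)$ is a derivation with $\tr d=0$, then $\varpi^{2a}d$ is
inner.
\end{lemma}

\begin{proof}
For $z\in J$ one has $0=\tr d(zb_{ij})=\varpi^a\tr(d(z)e_{ij})$, so
$\varpi^ad(J)=0$. With $X:=\sum_id(b_{i1})e_{1i}$, the second identity in
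\eqref{eq:z} yields
\[
\sum_id(z_i(x))e_{1i}=\varpi^ad(x)+\rho(x)X-X\rho(x)\,.
\]
The left side is annihilated by $\varpi^a$.
\end{proof}

\begin{proposition}
\label{pr:cocycle}
Suppose $B\subseteq\Mat_n(C)$ for a commutative $\mco$-algebra $C$, and that the
trace $T\colon B\to C$ takes values in a subalgebra $R$. Let
$\lambda\colon R\to\mco$ be a map of $\mco$-algebras with $\lambda T=\tr\rho$, and
set
\[
t:=2an^2+2a+\ord n\,.
\]
For each derivation $\delta\colon R\to\mco/\varpi^{k+t}$ there is a derivation
$d\colon B\to\Mat_n(\mco/\varpi^k)$ with $\tr d=\varpi^{2a}\delta T$ modulo
$\varpi^k$.
\end{proposition}

\begin{proof}
Fix $z,z'\in J$ and consider the matrix $(T(xx'))$, where $x$ runs through $z$ and
the $b_{ij}$, and $x'$ runs through $z'$ and the $b_{ij}$. It has size $n^2+1$ and
factors through $C^{n^2}$, so its determinant is zero. Its first row and column have
entries in $\Ker\lambda$, and $\lambda$ maps the complementary minor to
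$\pm\varpi^{2an^2}$. Therefore $\varpi^{2an^2}T(zz')$ lies in $(\Ker\lambda)^2$.

Set $k':=k+2a+\ord n$ and let $D$ be the reduction of $\delta T$ modulo
$\varpi^{k'}$. We have shown that $D(J^2)=0$. Hence there is a well-defined map
$\nu\colon J\to\Mat_n(\mco/\varpi^{k'})$ with
\[
\tr(\nu(z)X)=D(zx)\quad\text{whenever $X\in\Mat_n(\mco)$ and $\rho(x)=\varpi^aX$.}
\]
It is a map of $B$-bimodules because $D(xx')=D(x'x)$. By \eqref{eq:z} the formula
\[
d(x):=\sum_i\nu(z_i(x))e_{1i}
\]
defines a derivation. For $z\in J$ one has $z_i(z)=zb_{i1}$, so
$d(z)=\varpi^a\nu(z)$ and $\tr d(z)=\varpi^{2a}D(z)$.

Thus $\tr d-\varpi^{2a}D$ factors through $\rho(B)$. It vanishes on $1$ and on
commutators, and these span a submodule of $\rho(B)$ that contains
$n\varpi^{2a}\Mat_n(\mco)$. It is therefore annihilated by $n\varpi^{2a}$, that is,
it is zero modulo $\varpi^k$.
\end{proof}

The two losses in this proposition are of different kinds. The factor $\varpi^{2a}$
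contributes to the scalar in Theorem~\ref{intro:main}. The loss of precision $t$
does not, because we shall be free to take $k$ large.

\section{A reciprocity law}
\label{se:reciprocity}

We first fix the automorphic setting and list the published results that we use.
Then we construct the self-extensions and compute the action of inertia on them.

\begin{chunk}
\label{ch:forms}
Let $F^+$ be a totally real field, with ring of finite adeles $\mathbb A$, and $S$ a
finite set of finite places of $F^+$ containing those above $p$. There are two
cases.

In the \emph{unitary case} $F/F^+$ is a totally imaginary quadratic extension,
unramified at all finite places and split at those in $S$. The group $G$ is a
unitary group in $n\ge2$ variables for $F/F^+$, compact at the infinite places and
quasi-split at the finite ones.

In the \emph{quaternionic case} $F=F^+$ and $n=2$, and $G$ is the group of units of
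a totally definite quaternion algebra that is split at the finite places outside
$S$. We also fix a continuous character
$\omega\colon F^\times\backslash\mathbb A^\times\to\mco^\times$.

Fix a compact open subgroup $U=\prod_vU_v$ of $G(\mathbb A)$, hyperspecial outside
$S$. Fix an $\mco$-lattice $L$, stable under $U_p=\prod_{v\mid p}U_v$, in an
absolutely irreducible algebraic representation of $G(F^+\otimes\QQ_p)$ over $E$.
For an open subgroup $U'\subseteq U$ let $M(U')$ be the module of functions
\[
f\colon G(F^+)\backslash G(\mathbb A)\lra L\quad\text{with}\quad
u_pf(xu)=f(x)\quad\text{for }u\in U'\,.
\]
In the quaternionic case we also require $f(xz)=\omega(z)f(x)$ for central $z$. Set
$M:=M(U)$. Evaluation at double coset representatives gives
\begin{equation}
\label{eq:stabilizers}
M(U')\cong\bigoplus_xL^{\Gamma_x}\,,
\end{equation}
where the $\Gamma_x$ are the stabilizers, taken modulo the center in the
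quaternionic case. They are finite groups of order bounded independently of $U'$. We
fix a power $s$ of $p$ that is divisible by the $p$-part of each of these orders.

A finite place $w$ of $F$ is \emph{good} if it lies over a place $v\notin S$ with
$F_w=F^+_v$. We then identify $G(F^+_v)$ with $\GL_n(F_w)$ and $U_v$ with
$\GL_n(\mco_w)$. We write $\varpi_w$ for a uniformizer of $F_w$, write $q_w$ for the
order of its residue field, and $T_w$ for the Hecke operator of
$\diag(\varpi_w,1,\dots,1)$. The Artin map sends uniformizers to geometric Frobenius
elements, $\epsilon$ is the cyclotomic character, and $c\in G_{F^+}$ is a complex
conjugation.
\end{chunk}

\begin{chunk}
\label{ch:galois}
Let $Q$ be a finite set of good places lying over distinct places of $F^+$. Let
$U(Q)\subseteq U$ be the subgroup of elements that reduce to the identity at each
$w\in Q$. Then $M(U(Q))\otimes_\mco\ov E$ is a finite direct sum of nonzero spaces
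$\pi^{U(Q)}$, where the $\pi$ are irreducible admissible representations of
$G(\mathbb A)$. To each such $\pi$ is attached a continuous semisimple
representation $\rho_\pi\colon G_F\to\GL_n(\ov E)$ with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item
It is unramified at the finite places that are neither above $S$ nor in $Q\cup Q^c$.
At each good place $w$, including those in $Q$, one has
\[
\WD(\rho_\pi|_{G_{F_w}})^{\text{F-ss}}\cong\rec(\pi_w\otimes|\det|^{(1-n)/2})\,.
\]
\item
In the unitary case $\rho_\pi^c\cong\rho_\pi^\vee\otimes\epsilon^{1-n}$.
\item
At $w\mid p$ it is potentially semistable, with regular Hodge--Tate weights
determined by $L$, and inertial type determined by the local component of $\pi$.
Since $\pi^{U_p}\ne0$ only finitely many types occur. So $\rho_\pi$ becomes
semistable over a finite extension $F_w'/F_w$ independent of $\pi$ and $Q$.
\end{enumerate}
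For the unitary case see~\cite[Theorem~7.2.1]{EGH}, which rests on the base change
of Labesse~\cite{Labesse} and on Caraiani's theorem~\cite{Caraiani12}. For the
quaternionic case use the Jacquet--Langlands correspondence and the results
summarized in~\cite{Skinner}; one-dimensional $\pi$ give sums of two characters.

Let $\TT_Q$ be the $\mco$-algebra of endomorphisms of $M(U(Q))$ generated by the
$T_w$ for good $w\notin Q\cup Q^c$, and set $\TT:=\TT_\varnothing$. It is a
subalgebra of $\prod_\pi\ov E$. Let $B_Q$ be the image of $\mco[G_F]$ in
$\Mat_n(\prod_\pi\ov E)$ under the $\rho_\pi$; it is a finite $\mco$-algebra. Good
places have density one, so by (1) and Chebotarev's theorem the trace is a map
\[
T\colon B_Q\lra\TT_Q\,.
\]
Adjoining the other spherical Hecke operators at good places to $\TT$ does not
change its eigenspaces, again by (1), and so does not change congruence ideals.
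\end{chunk}

\subsection*{Auxiliary primes}
Fix $N\ge1$ and a good place $w$ with $q:=q_w\equiv1\bmod sp^N$.

\begin{chunk}
\label{ch:auxiliary}
Choose a surjective homomorphism $\log\colon\mco_w^\times\to\ZZ/p^N$ and a unit $b$
with $\log b=1$. Choose elements $\tau=\tau_w$ and $\vf=\vf_w$ of the Weil group of
$F_w$ lifting $\Art(b)$ and $\Art(\varpi_w)$. Thus $\tau$ generates the maximal
pro-$p$ quotient of inertia and $\vf$ is a Frobenius element.

Set $K:=\GL_n(\mco_w)$. Let $K_0$ be the subgroup of matrices whose reduction
stabilizes the line spanned by the first basis vector. Set
\[
\gamma:=\diag(b,1,\dots,1)\qquad\text{and}\qquad
\sU:=\sum_{x\in(\mco_w/\varpi_w)^{n-1}}
\begin{pmatrix}\varpi_w&x\\0&1_{n-1}\end{pmatrix}.
\]
\end{chunk}

\begin{lemma}
\label{le:local}
Let $\Pi$ be an irreducible admissible representation of $\GL_n(F_w)$ over $\ov E$,
and $\sigma$ a representation of $G_{F_w}$ with
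$\WD(\sigma)^{\textup{F-ss}}\cong\rec(\Pi\otimes|\det|^{(1-n)/2})$. Let $\theta$ be
a character of $(\mco_w/\varpi_w)^\times$, and $\Pi^\theta$ the subspace on which
each $u\in K_0$ acts by $\theta(u_{11})$. On $\Pi^\theta\otimes\sigma$ one has
\[
(\sigma(\vf)-\sU)(\sigma(\tau)-1)=0\,.
\]
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is ramified and $\Pi^\theta\ne0$. Write $\Pi$ as the
Langlands quotient of $I=\Pi_1\times\dots\times\Pi_h$, with the $\Pi_i$ essentially
square integrable, so that $\rec\Pi=\bigoplus_i\rec\Pi_i$. The map
$I^\theta\to\Pi^\theta$ is surjective.

Consider the normalized Jacquet module of $I$ for the upper parabolic subgroup of
type $(1,n-1)$. By~\cite[Proposition~6.7]{MP} the natural projection identifies
$I^\theta$ with the subspace on which $\mco_w^\times\times\GL_{n-1}(\mco_w)$ acts by
$\theta\otimes1$. It carries $\sU$ to $q^{(n-1)/2}$ times the action of
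$(\varpi_w,1)$. By~\cite[2.12]{BZ} and~\cite[9.5]{Zelevinsky}, the Jacquet module
has a filtration with one graded piece for each $i$ such that $\Pi_i$ is a twist
$\St_m(\mu)$ of a Steinberg representation, where $m\ge1$. That piece is
\[
\mu|\cdot|^{(m-1)/2}\otimes
\bigl(\Pi_1\times\dots\times\St_{m-1}(\mu|\cdot|^{-1/2})\times\dots\times\Pi_h\bigr)\,.
\]
It can contribute to $I^\theta$ only if each $\Pi_j$ with $j\ne i$ is an unramified
character of $F_w^\times$, and either $m=1$, or $m=2$ and $\mu$ is unramified. Since
$\sigma$ is ramified, $\Pi_i$ is then not an unramified character. So exactly one
piece contributes, and $I^\theta$ is a line on which $\sU$ acts by $\mu'(\varpi_w)$,
where $\mu':=\mu|\cdot|^{(m-n)/2}$.

On the other hand, the image of $\sigma(\tau)-1$ lies in a line on which the Weil
group acts by $\mu'\circ\Art^{-1}$. For $m=1$ this is the line on which inertia acts
nontrivially, and for $m=2$ it is the image of the monodromy operator. Thus
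$\sigma(\vf)$ also acts on it by $\mu'(\varpi_w)$.
\end{proof}

\begin{chunk}
\label{ch:ringA}
Let $Q=\{w_1,\dots,w_r\}$ be as in \ref{ch:galois}, with
$q_{w_j}\equiv1\bmod sp^N$ for each $j$, and choose $\tau_j,\vf_j$ as in
\ref{ch:auxiliary}. For $g\in G_F$ define elements of $\TT_Q$ by
\begin{align*}
Y_j(g)&:=T(\tau_jg)-T(g)\,,\\
Z_j(g)&:=\begin{cases}
T(g\vf_j)&\text{in the unitary case,}\\
2T(g\vf_j)-T(\vf_j)T(g)&\text{in the quaternionic case.}
\end{cases}
\end{align*}
By \ref{ch:galois}(1), $Y_j(g)$ annihilates the forms in $M(U(Q))$ that are fixed by
$\GL_n(\mco_{w_j})$. With indeterminates $\bs y=y_1,\dots,y_r$ set
\[
A_Q:=\frac{\TT_Q[y_1,\dots,y_r]}
{\bigl(s\,Y_j(g)-s\,y_jZ_j(g)\mid g\in G_F,\ 1\le j\le r\bigr)}\,.
\]
Then $M$ is an $A_Q$-module, with $\bs y$ acting as zero.
\end{chunk}

Here is the reciprocity law.

\begin{theorem}
\label{th:reciprocity}
The $A_Q$-module $M/p^NM$ deforms along $\bs y$.
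\end{theorem}

\begin{proof}
Fix $j$, drop it from the notation, and use \ref{ch:auxiliary} at $w=w_j$. Define a
homomorphism $\chi\colon K_0\to\ZZ/p^N$ by $\chi(u):=\log u_{11}$ in the unitary
case, and by $\chi(u):=\log(u_{11}/u_{22})$ in the quaternionic case. Set
$K_1:=\Ker\chi$, and let $K_2\subset K$ be the kernel of $\log\circ\det$. Let $M_i$
be the module of forms whose level is $K_i$ at $w$ and that of $U$ elsewhere. The
operator $\sU$ is the Hecke operator of $\diag(\varpi_w,1,\dots,1)$ on $M_0$ and on
$M_1$. A bar denotes reduction modulo $p^N$. Since $M$ and the $M_i$ are saturated
in $M(U(Q))$, their reductions are submodules of $\ov{M(U(Q))}$, on which $K$ and
$\TT_Q$ have commuting actions.

First we construct the extension. The group $\Delta:=K_0/K_1$ is cyclic of order
$p^N$, generated by $\gamma$. As $sp^N$ divides $q-1$, the map $\log$ kills every
element of $(\mco_w/\varpi_w)^\times$ whose order has $p$-part dividing $s$. Hence
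$\chi$ vanishes on the stabilizers in \eqref{eq:stabilizers} for $M_0$. It follows
that $M_1$ is free over $\mco[\Delta]$, with invariants $M_0$. So $\ov M_0$ is both
the kernel of $\gamma-1$ and the image of $\sum_i\gamma^i$ on $\ov M_1$. The
identity
\[
(\gamma-1)\sum_{i=0}^{p^N-1}i\gamma^i=p^N-\sum_{i=0}^{p^N-1}\gamma^i
\]
shows that $\ov M_0\subseteq(\gamma-1)\ov M_1$. Thus there is an exact sequence of
$\TT_Q$-modules
\[
0\lra\ov M_0\lra\{\tilde f\in\ov M_1\mid(\gamma-1)\tilde f\in\ov M\}
\xra{\ \gamma-1\ }\ov M\lra0\,.
\]
Choose representatives $k_i$ for $K/K_0$ and set $\Tr:=\sum_ik_i$. Pushing the
sequence out along $\Tr\circ\,\sU\colon\ov M_0\to\ov M$ gives an extension $X$ of
$\ov M$ by itself. Let $y_j$ act on $X$ as the composition $X\to\ov M\to X$, and let
the other indeterminates act as zero.

We must check the relations defining $A_Q$. Those with index different from $j$ hold
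because the corresponding elements $Y(g)$ annihilate $M_1$. Those with index $j$
amount to the following assertion: if $f\in\ov M$ and $\tilde f\in\ov M_1$ satisfy
$(\gamma-1)\tilde f=f$, then
\begin{equation}
\label{eq:law}
s\Tr\bigl(\sU\,Y(g)\tilde f\bigr)=s\,Z(g)f\qquad\text{for all }g\in G_F\,.
\end{equation}

Set $f':=\Tr\tilde f$. Since $u\tilde f=\tilde f+\chi(u)f$ for $u\in K_0$, one has
\[
kf'=f'+\chi'(k)f\quad\text{for }k\in K\,,
\]
where $\chi'\colon K\to\ZZ/p^N$ is the transfer of $\chi$. We claim that the
transfer of $u\mapsto\log u_{11}$ is $\log\circ\det$. It factors through
$\GL_n(\mco_w/\varpi_w)$ and kills transvections, whose order is prime to $p$. So it
suffices to evaluate it at $\gamma$. The value is a sum over the orbits of $\gamma$
on the lines in $(\mco_w/\varpi_w)^n$, in which an orbit of size $d$ contributes
$\log$ of the eigenvalue of $\gamma^d$ on any of its lines. The first coordinate
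line contributes $\log b$. On every other line the eigenvalue is $1$. This proves
the claim. Consequently
\[
\chi'=\begin{cases}
\log\circ\det&\text{in the unitary case,}\\
(2-(q+1))\log\circ\det=0&\text{in the quaternionic case.}
\end{cases}
\]
Thus $f'$ is fixed by $K_2$, respectively by $K$. For each stabilizer $\Gamma_x$ the
cokernel of $L^{\Gamma_x}\to(L/p^NL)^{\Gamma_x}$ is annihilated by $s$. Therefore
$sf'$ lies in $\ov M_2$, respectively in $\ov M$.

Consider the unitary case. Apply Lemma~\ref{le:local} to each $\pi_w$, multiply on
the right by $\rho_\pi(g)$, and take traces. This gives
\[
\sU\,Y(g)=Y(g\vf)\quad\text{on }M_1\,.
\]
The left side of \eqref{eq:law} is therefore $Y(g\vf)(sf')$. Now if $K$ acts on a
nonzero vector of $\pi_w$ through a character $\theta\circ\det$, then $\pi_w$ is a
twist of an unramified representation, and $\rho_\pi(\tau)$ is the scalar
$\theta(b)$. Hence $Y(g\vf)=T(g\vf)(\gamma-1)$ on $M_2$. As $(\gamma-1)f'=f$, this
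proves \eqref{eq:law}.

Consider the quaternionic case. Suppose $K_0$ acts on a vector of $\pi_w$ by
$\theta(u_{11}/u_{22})$. Extend $\theta$ to $F_w^\times$ by $\theta(\varpi_w)=1$,
and apply Lemma~\ref{le:local} to $\pi_w\otimes(\theta\circ\det)$ and the character
$\theta^2$. The conclusion reads
$(\rho_\pi(\vf)-\sU)(\rho_\pi(\tau)-\gamma^{-1})=0$, and taking traces as before
gives
\[
\sU\,Y(g)=Y(g\vf)+\bigl(T(g\vf)-T(g)\,\sU\bigr)(1-\gamma^{-1})\quad\text{on }M_1\,.
\]
Since $(1-\gamma^{-1})\tilde f=f$, the left side of \eqref{eq:law} equals
\[
Y(g\vf)(sf')+s(q+1)T(g\vf)f-s\,T(g)\Tr(\sU f)\,.
\]
The first term is zero because $sf'\in\ov M$. The $q(q+1)$ summands of $\Tr(\sU f)$
are distributed equally among the $q+1$ cosets defining $T_w$, so
$\Tr(\sU f)=qT_wf=qT(\vf)f$. As $q\equiv1\bmod p^N$, this proves \eqref{eq:law}.
\end{proof}

\section{Bounds for Selmer groups}
\label{se:bounds}

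In this section we prove Theorem~\ref{intro:main}. Fix a map of $\mco$-algebras
$\lambda\colon\TT\to\mco$ and a representation $\rho\colon G_F\to\GL_n(\mco)$ with
$\tr\rho=\lambda T$ that satisfies \eqref{eq:a}. Set $H:=G_{F(\mu_{p^\infty})}$. For
each $Q$ the representation $\rho$ factors through $B_Q$, and $\lambda$ induces an
augmentation of $\TT_Q$. The latter extends to $A_Q$ with $\lambda(y_j)=0$.

\begin{chunk}
\label{ch:selmer}
In the unitary case, \ref{ch:galois}(2) gives a nondegenerate pairing on $E^n$ whose
adjunction $X\mapsto X^*$ satisfies
\[
\rho(g)^*=\epsilon(g)^{1-n}\rho(cgc)^{-1}\,.
\]
It is symmetric by~\cite{BC}. We assume that the lattice has been chosen so that the
pairing is perfect on $\mco^n$, as is possible after enlarging $E$;
see~\cite[Lemma~2.1.5]{CHT}. The adjoint action of $G_F$ on $\fg=\Mat_n(\mco)$ is
extended to $G_{F^+}$ by letting $c$ act as $X\mapsto-X^*$.

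In both cases the trace form on $V:=\fg\otimes E$ is invariant and nondegenerate.
Let $\fg^\sharp\subset V$ be the lattice dual to $\fg$; it equals $\fg$ in the
unitary case. The local conditions $H^1_f$ of Bloch and Kato~\cite{BK} are defined
for a lattice by taking preimages, and for its divisible quotient by taking images,
at all places including the infinite ones. The conditions for a lattice and for its
Cartier dual are orthogonal under the local Tate pairing;
see~\cite[Proposition~3.8]{BK}. The dual Selmer group is
\[
\Sel^*:=H^1_f(F^+,(V/\fg^\sharp)(1))\,.
\]
We fix a generator of $\ZZ_p(1)$. For a cocycle $\kappa$ of $G_{F^+}$ with values in
$(V/\fg^\sharp)(1)$ we define a cocycle $\kappa'$ of $G_F$ with values in
$\Mat_n(E/\mco)(1)$ as follows. In the unitary case it is the restriction of
$\kappa$. In the quaternionic case it is the image of $\kappa$ under the map induced
by $X\mapsto2X$, and its values have trace zero. If $\kappa'$ is a coboundary, then
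so is $2\kappa$: apply corestriction, respectively the map induced by
$X\mapsto X-\frac12\tr X$.
\end{chunk}

For $g\in H$ the formula
\[
\psi_g(\kappa):=\tr(\kappa'(g)\rho(g))
\]
vanishes on coboundaries, so it defines a linear map $\psi_g\colon\Sel^*\to E/\mco$.
These maps detect most of the dual Selmer group.

\begin{lemma}
\label{le:detect}
If $\kappa\in\Sel^*$ and $\psi_g(\kappa)=0$ for all $g\in H$, then
$4\varpi^{3a}\kappa=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:inner}, applied with $B=\mco[H]$, the class $\varpi^{2a}\kappa'$
restricts to zero on $H$. It is thus inflated from
$H^1(\Gamma,\Mat_n(E/\mco)^H(1))$, where $\Gamma:=G_F/H$ is an open subgroup of
$\ZZ_p^\times$. By \eqref{eq:a}, multiplication by $\varpi^a$ carries
$\Mat_n(E/\mco)^H$ into the scalars. So $\varpi^{3a}\kappa'$ comes from
$H^1(\Gamma,(E/\mco)(1))$. If $\Gamma$ is procyclic, with generator $g$, this group
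is zero because $g-1$ is surjective on $(E/\mco)(1)$. Otherwise $p=2$ and
$-1\in\Gamma$, and the group is annihilated by $2$. Hence $2\varpi^{3a}\kappa'=0$,
and the last sentence of \ref{ch:selmer} applies.
\end{proof}

Next we show that cocycles obtained from automorphic forms satisfy the Bloch--Kato
conditions after a loss of precision that does not depend on $Q$. As in~\cite{NT},
the input at $p$ is a theorem of Liu.

\begin{lemma}
\label{le:conditions}
For each $l\ge1$ there is an integer $k_0\ge l$ with the following property. Let $Q$
be as in \textup{\ref{ch:galois}}, let $k\ge k_0$, and let
$d\colon B_Q\to\Mat_n(\mco/\varpi^k)$ be a derivation, with cocycle $\alpha$. Then at
each place $w\notin Q\cup Q^c$ of $F$ the class of $\alpha\bmod\varpi^l$ lifts to
$H^1_f(F_w,\Mat_n(\mco))$.
\end{lemma}

\begin{proof}
If $w$ is finite and not above $S$, then $\rho$ and $\alpha$ are unramified at $w$,
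and unramified classes lift to unramified classes. Finitely many places remain, so
we may fix one of them.

Define a subset $\mathcal X_k$ of the finite group $H^1(F_w,\Mat_n(\mco/\varpi^k))$.
For $w\nmid p$ it is the whole group. For $w\mid p$, fix an interval containing the
Hodge--Tate weights in \ref{ch:galois}(3). A class is in $\mathcal X_k$ if the
corresponding extension of $\rho\bmod\varpi^k$ by itself is, over $F_w'$, a quotient
of a lattice in a semistable representation with weights in that interval. The
$\mathcal X_k$ form an inverse system that does not depend on $Q$. The class of
$\alpha$ is in $\mathcal X_k$. Indeed, its extension is a finite $B_Q$-module, and
$B_Q$ is a lattice in a subrepresentation of a sum of copies of the $\rho_\pi$.

Since the sets $\mathcal X_k$ are finite, for large $k$ the image of $\mathcal X_k$
in $\mathcal X_l$ equals that of
$\varprojlim\mathcal X_k\subseteq H^1(F_w,\Mat_n(\mco))$. It remains to see that this
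limit lies in $H^1_f$. For infinite $w$ there is nothing to prove.
Liu~\cite{Liu} proves that a $p$-adic representation is semistable if all its
reductions modulo powers of $p$ are quotients of semistable lattices with weights in
a fixed interval. Thus for $w\mid p$ the limit lies in $H^1_g$. Finally, $\rho$ is
irreducible, so it comes from a cuspidal representation of $\GL_n$. By local-global
compatibility~\cite{Caraiani12,Caraiani14,Skinner} its Weil--Deligne representations
are generic. For its adjoint this gives $H^1_f=H^1_g$ when $w\mid p$, and
$H^1_f=H^1$ when $w\nmid p$; see~\cite[Remark~1.2.9]{Allen} and~\cite[\S1]{NT}.
\end{proof}

\begin{theorem}
\label{th:dual}
One has $\length(8\varpi^{5a}\Sel^*)\le\length(\mco/\eta_\lambda(M))$.
\end{theorem}

\begin{proof}
It suffices to prove the inequality with $\Sel^*$ replaced by its finite submodule
$\Sigma:=\Sel^*[\varpi^l]$, for each $l\ge1$.

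We begin with a series of choices, whose order matters. Represent each element of
$\Sigma$ by a cocycle whose values are annihilated by $\varpi^l$. Let $F'/F$ be a
finite Galois extension such that the associated cocycles $\kappa'$, and
$\rho\bmod\varpi^l$, factor through $\Gal(F'/F)$. Choose $g_1,\dots,g_r\in H$, with
$r\ge1$, such that the $\psi_{g_j}$ have the same common kernel on $\Sigma$ as all
the $\psi_g$. With $k_0$ from Lemma~\ref{le:conditions} and $t$ from
Proposition~\ref{pr:cocycle}, set
\[
k:=k_0+a+\ord s\qquad\text{and}\qquad N:=r(k+t)\,.
\]
By Chebotarev's theorem there is a set $Q=\{w_1,\dots,w_r\}$ of good places,
unramified in $F'$ and of distinct residue characteristics, such that $\vf_j$ agrees
with $g_j$ on $F'(\mu_{sp^N})$ for a suitable choice of decomposition group. In
particular $q_{w_j}\equiv1\bmod sp^N$, so the ring $A_Q$ of \ref{ch:ringA} is
defined.

Let $\delta\colon A_Q\to\mco/\varpi^{k+t}$ be any derivation.
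Proposition~\ref{pr:cocycle}, applied to $B_Q$ and $\TT_Q$, gives a derivation of
$B_Q$ whose cocycle $\alpha\colon G_F\to\Mat_n(\mco/\varpi^k)$ satisfies
\begin{equation}
\label{eq:trace}
\tr(\alpha(g)\rho(g))=\varpi^{2a}\delta T(g)\qquad\text{for }g\in G_F\,.
\end{equation}
We compute its ramification at $w_j$. Since $\rho(\tau_j)=1$, equation
\eqref{eq:trace} and the relations in $A_Q$ yield
\[
s\tr(\alpha(\tau_j)\rho(g))=s\varpi^{2a}\delta Y_j(g)
=s\varpi^{2a}\delta(y_j)\tr(\Theta_j\rho(g))\,.
\]
Here $\Theta_j$ is $\rho(\vf_j)$ in the unitary case and
$2\rho(\vf_j)-\tr\rho(\vf_j)$ in the quaternionic case. Given \eqref{eq:a} and the
inequality $k\ge l+a+\ord s$, it follows that
\begin{equation}
\label{eq:residue}
\alpha(\tau_j)\equiv\varpi^{2a}\delta(y_j)\,\Theta_j\pmod{\varpi^l}\,.
\end{equation}

Now let $\kappa$ be one of the chosen cocycles, and pair $\alpha\bmod\varpi^l$ with
$\kappa'$ using the trace form. By global reciprocity the local pairings
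$\langle\alpha,\kappa'\rangle_w\in E/\mco$ add up to zero. By
Lemma~\ref{le:conditions} they vanish for $w\notin Q\cup Q^c$. At $w_j$ the cocycle
$\kappa'$ is unramified, so the usual formula for the tame pairing reads
\[
\langle\alpha,\kappa'\rangle_{w_j}=u_j\tr(\alpha(\tau_j)\kappa'(\vf_j))\,,
\]
for a unit $u_j\in\ZZ_p^\times$ independent of $\alpha$ and $\kappa$. We claim that
\begin{equation}
\label{eq:relation}
\sum_{j=1}^r\delta(y_j)\cdot2\varpi^{2a}u_j\psi_{g_j}(\kappa)=0\,.
\end{equation}
In the quaternionic case this follows from \eqref{eq:residue}, because
$\tr\kappa'=0$.

In the unitary case the factor $2$ comes from the places $w_j^c$. As $\kappa'$ is
restricted from $F^+$, one has
$\langle\alpha,\kappa'\rangle_{w_j^c}=\langle\alpha^c,\kappa'\rangle_{w_j}$, where
$\alpha^c(g):=-\alpha(cgc)^*$ is the conjugate cocycle. With $h:=cgc$ one finds
\begin{align*}
\tr(\alpha^c(g)\rho(g))
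&=-\epsilon(g)^{1-n}\tr(\rho(h)^{-1}\alpha(h))\\
&=\epsilon(g)^{1-n}\tr(\alpha(h^{-1})\rho(h^{-1}))\\
&=\varpi^{2a}\epsilon(g)^{1-n}\,\delta T(h^{-1})\\
&=\varpi^{2a}\delta T(g)\,.
\end{align*}
The first equality is by \ref{ch:selmer}, the second is the cocycle relation, the
third is \eqref{eq:trace}, and the last is by \ref{ch:galois}(2). Thus $\alpha^c$
satisfies \eqref{eq:trace}, and hence also \eqref{eq:residue}. So $w_j$ and $w_j^c$
contribute equally, which proves \eqref{eq:relation}.

Let $\Omega\subset(E/\mco)^r$ be the image of $\Sigma$ under the map with components
$2\varpi^{2a}u_j\psi_{g_j}$, and let $\Lambda\subseteq\mco^r$ be its annihilator.
Thus $\Lambda$ contains $\varpi^l\mco^r$ and
$\length(\mco^r/\Lambda)=\length\Omega$. Equation \eqref{eq:relation} says that
$(\delta y_1,\dots,\delta y_r)$ lies in $\Lambda/\varpi^{k+t}\mco^r$, for every
$\delta$. By Theorem~\ref{th:reciprocity} we may apply Corollary~\ref{co:index} to
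the $A_Q$-module $M/p^NM$, with $k+t$ in place of $k$. For $m\in M[\fp]$ and
$\phi\in\Hom_\TT(M,\mco)$ it shows that $\varpi^{\length\Omega}$ divides $\phi(m)$ in
$\mco/\varpi^N$. Since $\length\Omega\le N$, the same holds in $\mco$. Therefore
\[
\length\Omega\le\length(\mco/\eta_\lambda(M))\,.
\]
By Lemma~\ref{le:detect} and the choice of the $g_j$, the kernel of
$\Sigma\to\Omega$ is annihilated by $8\varpi^{5a}$. So $8\varpi^{5a}\Sigma$ is a
quotient of $\Omega$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
The module $\Sel^*$ is cofinitely generated, so Theorem~\ref{th:dual} shows that it
is finite. Hence $H^1_f(F^+,V(1))=0$. The irreducibility of $\rho$ implies that $V$
and $V(1)$ have no invariants under $G_{F^+}$. Global duality therefore gives
\[
\dim_EH^1_f(F^+,V)=\sum_{v\mid p}\dim_E\bigl(D_{\mathrm{dR},v}(V)/\mathrm{Fil}^0\bigr)
-\sum_{v\mid\infty}\dim_EH^0(F^+_v,V)\,.
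\]
Both sums equal $[F^+:\QQ]\,n(n-1)/2$. For the first this is because the Hodge--Tate
weights are regular. For the second it is because the pairing in \ref{ch:selmer} is
symmetric for every choice of $c$, respectively because $\rho$ is totally odd. Thus
$\Sel(\rho)$ is finite as well.

Flach's generalization of the Cassels--Tate pairing~\cite{Flach90} is a perfect
pairing between the quotients of $\Sel(\rho)$ and $\Sel^*$ by their maximal divisible
submodules. So these two finite $\mco$-modules are isomorphic, and the inequality
follows from Theorem~\ref{th:dual}. It implies the statement on annihilators. For the
last assertion, Burnside's theorem and Nakayama's lemma show that one may take $a=0$.
\end{proof}

The inequality \eqref{eq:order} follows because $\Sel(\rho)[\varpi]$ is a subquotient
of $H^1(G_{F^+,S},\fg/\varpi\fg)$. It remains to explain why the setting of
\ref{ch:forms} is no restriction.

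\begin{chunk}
\label{ch:basechange}
Let $\Pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of
$\GL_n$ over a CM field $F_0$, where $n\ge2$. Take $E$ large enough, and let
$\rho_0\colon G_{F_0}\to\GL_n(\mco)$ be its Galois representation on a self-dual
lattice. Assume \eqref{eq:a} holds over $F_0$; for some $a$ this is the hypothesis
of~\cite[Theorem~A]{Thorne}. Twisting by a character changes neither $\fg$ nor $a$,
so by~\cite[Lemma~4.1.4]{CHT} we may assume that $\Pi$ is conjugate self-dual.

Let $S_0$ be the set of finite places of $F_0^+$ that divide $p$, or above which
$F_0$ or $\Pi$ is ramified. By weak approximation there is a totally real quadratic
extension $F^+/F_0^+$ that is locally isomorphic to $F_0/F_0^+$ at each place in
$S_0$, and is ramified at some place outside $S_0$. Set $F:=F^+F_0$. Then $F/F^+$ is
unramified at all finite places and split above $S_0$. The extra ramified place
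ensures that $\rho:=\rho_0|_{G_F}$ satisfies \eqref{eq:a} with the same $a$, so the
base change of $\Pi$ is cuspidal. Since $[F^+:\QQ]$ is even, a unitary group as in
\ref{ch:forms} exists, and the base change descends to it
by~\cite[Th\'eor\`eme~5.4]{Labesse}. This gives a module $M$ and an eigensystem
$\lambda$. Restriction followed by corestriction is multiplication by $2$, so
Theorem~\ref{intro:main} yields
\[
\length\bigl(16\varpi^{5a}\cdot H^1_f(F_0^+,\fg\otimes E/\mco)\bigr)
\le\length(\mco/\eta_\lambda(M))\,.
\]

For a non-CM regular algebraic Hilbert cusp form, the Zariski closure of the Galois
image contains $\mathrm{SL}_2$, so \eqref{eq:a} holds at every prime $p$. If the base
field has even degree, or the form is square integrable at some finite place, then it
transfers to a definite quaternion algebra and Theorem~\ref{intro:main} applies as it
stands. Otherwise a totally real quadratic base change, ramified at a new place, gives
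the inequality just displayed.
\end{chunk}

\end{document}
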